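\documentclass{article}

\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ccd}{ccd}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
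\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\sHom}{\mathcal{H}om}
\setlist[enumerate]{label=(\arabic*)}

\title{On the cohomological dimension of Siegel modular varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d=\frac12g(g+1)$. We prove that in every characteristic $p>0$ the Siegel modular variety of genus $g$ has coherent cohomological dimension at most $d-\lceil g/2\rceil$. There is no condition on $p$ or $g$. For the ordinary locus we obtain the exact value $d-g$. This carries Fan's bound $d-2$ from characteristic zero to all positive characteristics, and replaces the constant $2$ there by a linear function of $g$. We deduce a Lefschetz theorem for higher cohomology along the boundary and a comparison theorem for the integral model.
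\end{abstract}

\section{Introduction}

Generating series of special cycles, as in Kudla's work \cite{Kud97}, are at first only formal series, so one wants to know when a formal modular form is a true one. Bruinier and Raum answered this for Siegel modular forms of level one in \cite{BR15}. In \cite{BR24} they reduced the question for general level to a bound on the coherent cohomological dimension of the Siegel modular variety. Fan \cite{Fan25} proved this bound in characteristic zero: for $g\geq2$ the cohomological dimension is at most $d-2$, where $d=\frac12g(g+1)$. A cohomological approach to modularity over $\ZZ$ has been studied by Flores \cite{Flo24}.

Fan's argument uses the Zariski density of all Hecke orbits and the description of the fundamental group coming from the complex uniformization. Neither is available modulo $p$. In this paper we give a different argument, which works in every positive characteristic and gains an amount proportional to $g$.

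For a noetherian scheme $X$, the \emph{coherent cohomological dimension} $\ccd(X)$ is the largest $i$ such that $H^i(X,\cF)\neq0$ for some coherent sheaf $\cF$. For $N\geq3$, let $A_{g,N}$ be the moduli scheme over $\ZZ[1/N]$ of principally polarized abelian varieties of dimension $g$ with full level $N$ structure.

\begin{thm}[Theorems \ref{ccd_bound} and \ref{ordinary}]\label{main_thm}
Let $k$ be a field of characteristic $p>0$ with $p\nmid N$. For every $g\geq1$,
$$
d-g\ \leq\ \ccd(A_{g,N}\otimes k)\ \leq\ d-\Big\lceil\frac g2\Big\rceil=\Big\lfloor\frac{g^2}{2}\Big\rfloor .
$$
The ordinary locus of $A_{g,N}\otimes k$ has coherent cohomological dimension exactly $d-g$.
\end{thm}

The upper bound is smaller than $d-2$ for $g\geq5$. For a fixed $p$ and all $g$, we have found no bound in the literature beyond the value $d-1$ given by Lichtenbaum's theorem. The lower bound is classical, since the locus of $p$-rank zero is complete of codimension $g$. The conjecture recorded in \cite{Fan25} gives the value $d-g$ in characteristic zero, and it is natural to expect the same value in characteristic $p$. We do not prove this. Theorem \ref{main_thm} determines $d-\ccd$ up to a factor of two, and Remark \ref{limit} explains where the factor is lost. The proof is specific to positive characteristic.

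Our tool is the following class of abelian subvarieties.

\begin{defn}\label{factor}
Let $(A,\lambda)$ be a polarized abelian variety in characteristic $p$, with $\deg\lambda$ prime to $p$. A \emph{factor} of $A$ is an abelian subvariety $B$ whose induced polarization has degree prime to $p$. This number is the \emph{degree} of $B$. We write $\Pi_m(A)$ for the finite poset of superspecial factors $B\neq0,A$ of degree at most $m$.
\end{defn}

As $A$ varies, the augmented cochain complexes of the posets $\Pi_m(A)$ form a complex $K_m$ of \'etale $\Fp$-sheaves, with a map $K_m\to\Fp$. We write $(K_m)_S$ for its restriction to a locally closed subset $S$, extended by zero. The geometric content of the paper is the next statement.

\begin{thm}[Theorem \ref{stratum}]\label{intro_stratum}
Let $S$ be an Ekedahl--Oort stratum of $A_{g,N}\otimes\overline{\mathbb F}_p$. If $g\in\{1,3\}$, assume that $S$ is not the superspecial stratum. Then for every quasi-coherent sheaf $\cF$,
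$$
\varinjlim_m\ext^i_{\Fp}\big((K_m)_S,\cF\big)=0\qquad\text{for } i>g^2/2.
$$
\end{thm}

The map $K_m\to\Fp$ is dominated by a complex built from Hecke translates of products $A_{g_0}\times\dots\times A_{g_j}$, so Theorem \ref{main_thm} follows by induction on $g$. We record two consequences.

\begin{thm}[Corollaries \ref{lef} and \ref{integral}]\leavevmode
\begin{enumerate}
\item Let $\cE$ be a vector bundle on a smooth projective toroidal compactification of $A_{g,N}\otimes\overline{\mathbb F}_p$. Restriction to the formal completion along the boundary is bijective on $H^i(\cE)$ for $i<\lceil g/2\rceil-1$, and injective for $i=\lceil g/2\rceil-1$.
\item Let $\cF$ be a coherent sheaf on the $\ZZ[1/N]$-scheme $A_{g,N}$. Then $H^i(A_{g,N},\cF)\to H^i(A_{g,N}\otimes\QQ,\cF_\QQ)$ is surjective for $i>g^2/2$ and bijective for $i>g^2/2+1$.
\end{enumerate}
\end{thm}

The argument follows the pattern of Quillen's method for homological stability, with a highly connected poset of splittings; compare \cite{vdKL11}. Its main geometric input is the theorem of Boxer \cite{Box15}, also obtained by Goldring and Koskivirta \cite{GK19}, that the Ekedahl--Oort strata of the minimal compactification are affine. This makes Theorem \ref{intro_stratum} a local question on the minimal compactification. At a boundary point we use Fourier--Jacobi expansions, as in \cite{Lan16}, together with the theorem of Borel and Serre on the cohomological dimension of congruence subgroups of $\GL_r(\ZZ)$.

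Section 2 collects facts on cohomological dimension and constructible sheaves. Section 3 bounds the connectivity of posets of unimodular submodules. Section 4 relates these posets to Ekedahl--Oort strata, and Section 5 treats the boundary. The main theorems are proved in Section 6.

\section{Cohomological dimension and constructible sheaves}

In this section all schemes are noetherian, separated and of finite dimension. The bound $\ccd(X)$ also applies to quasi-coherent sheaves. The following facts are standard; see \cite{Har68} and \cite[Chap. III, \S3]{Har70}.

\begin{lemma}\label{standard}\leavevmode
\begin{enumerate}
\item If $Y\to X$ is affine, then $\ccd(Y)\leq\ccd(X)$, with equality if the map is finite and surjective. If it is proper with fibres of dimension at most $e$, then $\ccd(Y)\leq\ccd(X)+e$.
\item For quasi-projective varieties, $\ccd$ is unchanged by extension of the ground field and is subadditive in products. An irreducible variety $X$ which is not complete has $\ccd(X)<\dim X$.
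\item If $X$ is quasi-affine and $H^i(X,\cO_X)=0$ for all $i>e$, then $\ccd(X)\leq e$.
\end{enumerate}
\end{lemma}

Now let $X$ be a scheme over $\Fp$. We regard a quasi-coherent sheaf $\cF$ as an \'etale sheaf of $\Fp$-vector spaces. For a bounded complex $K$ of constructible $\Fp$-sheaves, $\ext^i_X(K,\cF)$ is taken in this category. It commutes with filtered colimits in the second variable. If $Z$ is locally closed, then $\ext^i_X((\Fp)_Z,\cF)$ is the usual local cohomology group $H^i_Z(X,\cF)$.

\begin{defn}
Let $f:Y\to X$ be an immersion or a finite unramified morphism. We say that $f$ is \emph{defined by $c$ equations} if, \'etale locally on $X$ and $Y$, it identifies $Y$ up to nilpotents with the zero locus of $c$ functions.
\end{defn}

This property is stable under base change. If $X$ and $Y$ are smooth equidimensional varieties, it holds with $c=\dim X-\dim Y$.

\begin{lemma}\label{support}
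Let $f:Y\to X$ be defined by $c$ equations, and let $\cF$ be quasi-coherent on $X$.
\begin{enumerate}
\item We have $R^bf^!\cF=0$ for $b>c$. Each $R^bf^!\cF$ is the union of an increasing sequence of subsheaves, starting at $0$, whose successive quotients are quasi-coherent $\cO_Y$-modules.
\item If $\cE$ is a locally constant constructible sheaf on $Y$, then $\ext^a_X(f_!\cE,\cF)=0$ for $a>c+\ccd(Y)$.
\item If $f$ is a closed immersion, then
$$
\ccd(X)\leq\max\{\ccd(X\setminus Y),\,c+\ccd(Y)\},\qquad
\ccd(X\setminus Y)\leq\max\{\ccd(X),\,c+\ccd(Y)-1\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
\'Etale locally, $R^bf^!\cF$ is the local cohomology sheaf $\cH^b_Y(\cF)$. It vanishes for $b>c$, and we filter it by the subsheaves killed by the powers of the ideal of $Y$. This gives (1). Part (2) follows from the spectral sequence
$$
H^a(Y,\cE^\vee\otimes_{\Fp}R^bf^!\cF)\Longrightarrow\ext_X^{a+b}(f_!\cE,\cF),
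$$
since tensoring with $\cE^\vee$ preserves quasi-coherence. Part (3) follows from (2) and the long exact sequence of local cohomology.
\end{proof}

In particular, if $X$ is a smooth variety over an algebraically closed field and $\cE$ is any constructible sheaf, then a stratification by smooth subvarieties gives
\begin{equation}\label{dimbound}
\ext^a_X(\cE,\cF)=0\qquad\text{for }a>\dim X .
\end{equation}

\begin{lemma}\label{unramified}
Let $f:Y\to X$ be finite and unramified.
\begin{enumerate}
\item If $X$ is a scheme over a ring $R_1$, then $\ext^i_X(f_*\Fp,\cF)$ commutes with flat base change $R_1\to R_2$.
\item If the stalks of $f_*\Fp$ have constant dimension along a locally closed subset $W$, then $f_*\Fp$ is locally constant on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an \'etale neighbourhood of a point $x$, the scheme $Y$ is a disjoint union of closed subschemes $Y_j$ through $x$. There $R\sHom(f_*\Fp,\cF)$ is a direct sum of local cohomology complexes. So it has quasi-coherent cohomology and commutes with flat pullback, which gives (1). In (2), for $x\in W$, the hypothesis forces every $Y_j$ to contain the preimage of $W$.
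\end{proof}

An inverse system of sheaves $(\cE_m)$ is \emph{pro-zero} if for each $m$ some transition map $\cE_{m'}\to\cE_m$ vanishes.

\begin{lemma}\label{prozero}
Let $(K_m)$ be an inverse system of uniformly bounded complexes of constructible sheaves. Suppose that $\ext^a_X(\cH^b(K_m),\cF)=0$ for $a>\alpha$ and all $b,m$, and that $(\cH^b(K_m))_m$ is pro-zero for $b<\beta$. Then $\varinjlim_m\ext^i_X(K_m,\cF)=0$ for $i>\alpha-\beta$.
\end{lemma}

\begin{proof}
Take the colimit of the spectral sequences $\ext_X^a(\cH^b(K_m),\cF)\Rightarrow\ext_X^{a-b}(K_m,\cF)$.
\end{proof}

\section{Posets of unimodular submodules}

From now on $k=\overline{\mathbb F}_p$, and $E$ is a fixed supersingular elliptic curve over $k$. The ring $\fO=\End(E)\otimes\ZZ_{(p)}$ is a noncommutative discrete valuation ring. Its residue field is $\mathbb F_{p^2}$, on which quaternion conjugation induces the nontrivial automorphism.

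\begin{defn}
A \emph{Hermitian module} is a finite free right module $L$ over $\fO$ or over $\mathbb F_{p^2}$, with a Hermitian form. We write $\nu(L)$ for the rank of the induced form over $\mathbb F_{p^2}$. A submodule is \emph{unimodular} if its Gram matrix is invertible. Let $P(L)$ be the poset of nonzero unimodular submodules, and let $P^\circ(L)=P(L)\setminus\{L\}$.
\end{defn}

Diagonalizing over $\mathbb F_{p^2}$ gives $L=U_0\perp L_0$, where $U_0$ is unimodular with an orthogonal basis and $\nu(L_0)=0$. If $U\in P(L)$ has rank $u$, then $L=U\perp U^\perp$ and $\nu(U^\perp)=\nu(L)-u$. The elements above $U$ form a copy of $P(U^\perp)$ in $P(L)$, and a copy of $P^\circ(U^\perp)$ in $P^\circ(L)$. For a direct summand $L'\subset L$ of corank $e$ we have
\begin{equation}\label{corank}
\nu(L')\geq\nu(L)-2e.
\end{equation}

For a poset $P$, let $\kappa(P)$ be the least $b$ with $\widetilde H_{b-1}(P,\Fp)\neq0$, or $\infty$ if there is none. Thus $\kappa(P)\geq1$ means that $P$ is nonempty, and $\kappa(P)\geq2$ that it is connected. The function $\kappa$ is additive in joins. We use the following form of Quillen's fibre theorem; see \cite{Qui78} and \cite[\S2]{PW}.

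\begin{lemma}\label{fibre}
Let $f:P\to P'$ be an order-preserving map of posets of finite height. Suppose that $\kappa(f^{-1}(P'_{\leq y}))+\kappa(P'_{>y})\geq b$ for all $y\in P'$. Then
$$
\kappa(P')\geq\min\{\kappa(P),b+1\},\qquad \kappa(P)\geq\min\{\kappa(P'),b\}.
$$
\end{lemma}

The poset of nondegenerate subspaces of a unitary space is spherical when the field is large compared with the dimension \cite{DGM09}. We need weaker bounds which hold for every $p$ and allow a radical.

\begin{prop}\label{conn}
For every Hermitian module $L$ we have $\kappa(P(L))\geq\nu(L)/2$. If $\nu(L)\geq1$, then $\kappa(P(L))\geq(\nu(L)+1)/2$.
\end{prop}

\begin{proof}
Put $\nu=\nu(L)$ and write $L=U_0\perp L_0$ as above. The cases $\nu\leq1$ are clear. Let $\nu=2$, and let $x_1,x_2$ be an orthogonal basis of $U_0$. Every element of $P(L)$ lies in one of the form $\langle x_1+y_1,x_2+y_2\rangle$ with $y_i\in L_0$. The path
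$$
\langle x_1,x_2\rangle\supset\langle x_2\rangle\subset\langle x_1+y_1,x_2\rangle\supset\langle x_1+y_1\rangle\subset\langle x_1+y_1,x_2+y_2\rangle
$$
shows that $P(L)$ is connected.

For $\nu\geq3$ we use induction on the rank of $L$. If $L_0=0$, then $P(L)$ has a largest element. Otherwise choose a direct summand $L'\supset U_0$ of corank one, so that $\nu(L')=\nu$. We apply Lemma \ref{fibre} to $P(L')\to P(L)$. For $U\in P(L)$ of rank $u$, the two posets to consider are $P(U\cap L')$ and $P(U^\perp)$. By \eqref{corank},
$$
\nu(U\cap L')+\nu(U^\perp)\geq(u-2)+(\nu-u)=\nu-2\geq1 .
$$
One of the two terms on the left is therefore positive, and by induction we may take $b=(\nu-1)/2$. Also $\kappa(P(L'))\geq(\nu+1)/2$ by induction, and the result follows.
\end{proof}

The \emph{frame complex} of a nondegenerate Hermitian space is the simplicial complex whose simplices are the sets of mutually orthogonal nondegenerate lines.

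\begin{thm}[Piterman--Welker {\cite[Thms. 1.1 and 1.2]{PW}}]\label{frames}
The frame complex of a nondegenerate Hermitian space over $\mathbb F_{p^2}$ is connected in dimension $4$ and simply connected in dimension $5$.
\end{thm}

\begin{prop}\label{conn_proper}
Let $L$ be unimodular of rank $n\geq1$. Then $\kappa(P^\circ(L))\geq(n-1)/2$. If $n\notin\{1,3\}$, then $\kappa(P^\circ(L))\geq n/2$.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Choose a unimodular $L'\subset L$ of corank one. Since $P(L')$ is contractible, Lemma \ref{fibre} for $P(L')\to P^\circ(L)$ gives
\begin{equation}\label{recursion}
\kappa(P^\circ(L))\geq1+\min_{U\in P^\circ(L)}\big\{\kappa(P(U\cap L'))+\kappa(P^\circ(U^\perp))\big\}.
\end{equation}
If $U$ has rank $u$, the term in braces is at least $(u-2)/2+(n-u-1)/2$. This proves the first bound. As $\kappa$ is an integer, it also proves the second for even $n$.

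Let $n\geq7$ be odd. The term in braces in \eqref{recursion} is at least $(n-1)/2$ for $u=1$ and at least $(n-2)/2$ for $u=2$, by induction. For $u\geq3$ it is at least $(u-1)/2+(n-u-1)/2$, by the second part of Proposition \ref{conn}. So $\kappa(P^\circ(L))\geq n/2$.

It remains to treat $n=5$. Suppose first that $L$ is a vector space over $\mathbb F_{p^2}$; for this case see also \cite{BS04}. The poset of frames with at most four lines is simply connected by Theorem \ref{frames}. Taking the span maps it to $P^\circ(L)$, and the preimage of $P^\circ(L)_{\leq U}$ is the frame complex of $U$. For $u\leq3$ both this complex and $P^\circ(U^\perp)$ are nonempty. For $u=4$ the frame complex is connected. Lemma \ref{fibre} with $b=2$ gives $\kappa(P^\circ(L))\geq3$.

Now let $L$ be an $\fO$-module of rank $5$, with reduction $\bar L$, and consider $P^\circ(L)\to P^\circ(\bar L)$. Let $\bar U\in P^\circ(\bar L)$ have dimension $u$, and let $L_1\subset L$ be its inverse image. Then $\nu(L_1)=u$, and the preimage of $P^\circ(\bar L)_{\leq\bar U}$ is $P(L_1)$. Lemma \ref{fibre} applies with $b=(u+1)/2+(4-u)/2=5/2$, so $\kappa(P^\circ(L))\geq5/2$.
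\end{proof}

\section{Superspecial factors and Ekedahl--Oort strata}

We fix $N\geq3$ prime to $p$ and write $A_n=A_{n,N}\otimes k$. Individual abelian varieties are taken over algebraically closed extensions of $k$. An abelian variety of dimension $u$ is \emph{superspecial} if its $a$-number is $u$. By \cite{Oor75} it is then a product of supersingular elliptic curves, so the condition is equivalent to being prime-to-$p$ isogenous to $E^u$.

Let $A$ be principally polarized. For $x\in\Hom(E,A)$ let $x^\dagger:A\to E$ be the dual map. The form $x^\dagger y$ makes $\Hom(E,A)$ a positive definite Hermitian lattice over $\End(E)$. Sublattices and ranks are always taken over $\End(E)$. If $\Lambda$ is such a lattice and $x_1,\dots,x_u\in\Lambda$ form a basis of $\Lambda\otimes\QQ$, the \emph{discriminant} of $\Lambda$ is
$$
\deg\big((x_i^\dagger x_j):E^u\to E^u\big)\,\big/\,\big[\Lambda:\textstyle\sum x_i\End(E)\big].
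$$
Up to a constant depending on the rank, this is the covolume of $\Lambda$. Hence a lattice has only finitely many sublattices of bounded discriminant. We put $\Lambda_{(p)}=\Lambda\otimes\ZZ_{(p)}$ and $\nu(\Lambda)=\nu(\Lambda_{(p)})$. Let $P_m(\Lambda)\subset P(\Lambda_{(p)})$ consist of the unimodular modules $\Lambda'_{(p)}$, where $\Lambda'\subset\Lambda$ is a nonzero sublattice of discriminant at most $m$. These finite posets exhaust $P(\Lambda_{(p)})$.

\begin{lemma}\label{dictionary}
The map $B\mapsto\Hom(E,B)_{(p)}$ identifies the poset of nonzero superspecial factors of $A$ of degree at most $m$ with $P_m(\Hom(E,A))$.
\end{lemma}

\begin{proof}
If $B$ is a superspecial factor, a prime-to-$p$ isogeny $x:E^u\to B$ gives a basis of $\Hom(E,B)_{(p)}$ with invertible Gram matrix. The lattice $\Hom(E,B)$ is saturated in $\Hom(E,A)$. The components of $x$ generate a sublattice of index $\deg(x)^2$, as one sees on Tate modules, so the discriminant of $\Hom(E,B)$ is the degree of $B$. Conversely, a unimodular module has a basis in $\Hom(E,A)$. This gives $x:E^u\to A$ with $\deg(x^\dagger x)$ prime to $p$, and the image of $x$ is the required factor.
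\end{proof}

Let $Y_{m,j}$ classify points $A$ of $A_n$ together with a flag $0\neq B_1\subsetneq\dots\subsetneq B_j\neq A$ of factors of degree at most $m$. A factor of degree $e$ corresponds to a Rosati-symmetric idempotent in $\frac1e\End(A)$. Endomorphisms of bounded norm are represented by a finite unramified scheme, so $Y_{m,j}\to A_n$ is finite and unramified. A flag decomposes $A$ up to prime-to-$p$ isogeny into $j+1$ orthogonal pieces, and each piece is prime-to-$p$ isogenous to a principally polarized variety. These isogenies have bounded degree and \'etale kernels. Hence:
\begin{equation}\label{product}
\parbox{0.85\textwidth}{each connected component of $Y_{m,j}$ has a finite \'etale cover which is finite \'etale over a component of some $A_{n_0}\times\dots\times A_{n_j}$, with $n_i\geq1$ and $\sum n_i=n$, compatibly with $p$-divisible groups.}
\end{equation}

We recall the Ekedahl--Oort stratification from \cite{Oor01}; see also \cite{EvdG09}. Let $M$ be the Dieudonn\'e module of a point $A$ of $A_n$. Then $M/pM$ has a complete flag $(M_i)_{0\leq i\leq2n}$ with
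$$
\mathsf V M_i=M_{\psi(i)},\qquad \mathsf F^{-1}M_i=M_{n+i-\psi(i)},
$$
where $\psi(n+i)=i+\psi(n-i)$ for $0\leq i\leq n$. The function $\psi$ and the isomorphism class of $A[p]$ determine each other. The points with a given $\psi$ form a smooth quasi-affine stratum of pure dimension $\psi(1)+\dots+\psi(n)$. Put $w_i=\psi(i)-\psi(i-1)\in\{0,1\}$. One can choose the flag and an adapted basis $e_1,\dots,e_{2n}$ so that, up to sign,
$$
\mathsf Ve_i=e_{\psi(i)}\quad(w_i=1),\qquad \mathsf Fe_{n+i-\psi(i)}=e_i\quad(w_i=0),
$$
and all other values of $\mathsf F$ and $\mathsf V$ on the basis are zero. Let $\pi$ be the permutation which sends $i$ to $\psi(i)$ if $w_i=1$, and to $n+i-\psi(i)$ if $w_i=0$. The cycles of $\pi$ give the indecomposable summands of $A[p]$. The copies of $E[p]$ correspond to the $2$-cycles $(i,j)$ with $w_i=0$ and $w_j=1$.

\begin{defn}
Let $z$ be the largest $i\leq n$ with $\psi(i)=0$. The stratum is \emph{small} if $2z\geq n$, and \emph{large} otherwise. For $n=0$ the unique stratum is small.
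\end{defn}

The small strata are those contained in the supersingular locus. Part (2) below is close to their description in \cite{CO11,Har10}, and we include a proof.

\begin{lemma}\label{EO}
Let $S\subset A_n$ be a stratum of dimension $\delta$, and let $A$ be a point of $S$.
\begin{enumerate}
\item If $S$ is large, then $\delta>n/2$.
\item If $S$ is small, then $\nu(\Hom(E,A))\geq n-2\delta$.
\item Suppose that $A[p]\cong E[p]^u\times G$. Then $G$ is the type of a stratum $S'\subset A_{n-u}$ which depends only on $S$ and $u$. Either $S$ and $S'$ are both large, or they are both small and have the same dimension.
\end{enumerate}
\end{lemma}

\begin{proof}
The dimension formula gives $\delta\geq n-z$, hence (1).

For (2), let $M'$ and $M''$ be the inverse images of $M_{n+z}$ and $M_z$ in $M$. Since $\psi(z)=\psi(n-z)=0$, we have $\mathsf F^{-1}M_z=M_{n+z}$ and $\mathsf VM_{n+z}=M_z$. So $\mathsf FM'$ and $\mathsf VM'$ lie in $M''$. All three have colength $n$ in $M'$, so they are equal, and $M'$ has $a$-number $n$. Thus there is an isogeny of degree $p^{n-z}$ between $A$ and a superspecial variety. After dualizing if necessary, we get an isogeny $x:E^n\to A$ such that $\deg(x^\dagger x)$ has $p$-part $p^{2(n-z)}$. At most $2(n-z)\leq2\delta$ elementary divisors of the matrix $x^\dagger x$ over $\fO$ are non-units, which proves (2).

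For (3), the Krull--Schmidt theorem determines $G$ and reduces us to $u=1$. Let $(i,j)$ be a $2$-cycle with $w_i=0$ and $w_j=1$, and put $l=\psi(i)$. Then $j=n+i-l>n$ and $i=\psi(j)\leq n$. The symmetry of $\psi$ gives $\psi(n-i+l)=l$. Deleting $e_i$ and $e_j$ leaves a basis of the same shape for $G$. So the first $n-1$ letters of the word of $G$ are obtained by deleting $w_i$ from $w_1\cdots w_n$. As $G$ is self-dual, these letters determine the whole word, and they define $S'$. Write $z'$ for the invariant of $S'$.

Suppose that $l=0$. Then $z\geq i$. Also $\psi(n-i)=0$ and $w_{n+1-i}=1-w_{n+i}=0$, so $z\geq n+1-i$. Hence $2z\geq n+1$. We have deleted one of the initial zeros, so $z'=z-1$ and the dimension is unchanged. Both strata are small.

Suppose that $l>0$. There are $i-l$ zeros among $w_1,\dots,w_i$, and the last of them comes after a one. So $z\leq i-l-1$ and $z'=z$. The equality $\psi(n-i+l)=l$ gives $z\leq n-i$. Hence $2z\leq n-2$, and both strata are large.
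\end{proof}

\begin{cor}\label{Smu}
Let $S_{m,u}$ be the reduced scheme of pairs $(A,B)$, where $A\in S$ and $B$ is a superspecial factor of dimension $u$ and degree at most $m$. It is finite and unramified over $S$. If nonempty, it is smooth of pure dimension $\dim S'$, and the polarized abelian scheme $B$ is \'etale locally constant on it. If $S$ is small, then $S_{m,u}\to S$ is finite \'etale.
\end{cor}

\begin{proof}
The cases $u=0$ and $u=n$ are clear. Otherwise, under \eqref{product}, $S_{m,u}$ corresponds to a union of components of the product of $S'$ with the finite superspecial locus of $A_u$. For the last assertion, an unramified map between smooth varieties of the same dimension is \'etale.
\end{proof}

\section{Cohomological dimension near the boundary}

In this section we describe an Ekedahl--Oort stratum near a point of the minimal compactification, and bound the cohomological dimension of certain subsets there.

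Fix a sufficiently fine smooth projective cone decomposition $\Sigma$. Let $A_g^\Sigma\to A_g^{\min}$ be the map from the toroidal to the minimal compactification, and let $D$ be the boundary divisor. The variety $A_g^{\min}$ is stratified by copies of $A_n$ with $0\leq n\leq g$. We write $r=g-n$. For an Ekedahl--Oort stratum $S\subset A_g$, let $S^{\min}$ be the set of points $B$ of these copies such that $B[p]\times(\mu_p\times\ZZ/p)^r$ is the type of $S$.

\begin{thm}[Boxer \cite{Box15}]\label{affine}
The set $S^{\min}$ is a locally closed affine subvariety of $A_g^{\min}$.
\end{thm}

Fix a closed point $x\in S^{\min}$, lying on a copy of $A_n$. Let $S_0\subset A_n$ be the Ekedahl--Oort stratum of $x$. Put $s=\dim S$ and $\delta=\dim S_0$. Adding an ordinary factor puts a letter $1$ in front of the word $w$, so
\begin{equation}\label{dimS}
s=\delta+rn+r(r+1)/2.
\end{equation}
Let $R$ and $R_0$ be the complete local rings of $S^{\min}$ and $S_0$ at $x$. Let $S^\Sigma\subset A_g^\Sigma$ be the reduced preimage of $S^{\min}$, and put
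$$
\cX=S^\Sigma\times_{S^{\min}}\spec R,\qquad S_x=S\times_{S^{\min}}\spec R=\cX\setminus D .
$$
Thus $\cX$ is projective over $R$, and $S_x$ is open in $\spec R$.

We use the boundary charts of Faltings and Chai \cite[Chaps. IV and V]{FC90}. For their restriction to Ekedahl--Oort strata see \cite{Box15,LS18}. Let $\cB$ be the universal abelian scheme over $R_0$, and let $\Gamma\subset\GL_r(\ZZ)$ be the principal congruence subgroup of level $N$. Let $\Omega^\circ$ be the cone of positive definite real quadratic forms in $r$ variables, and $\Omega$ its rational closure. The charts have the following properties.

\begin{enumerate}[label=(\alph*)]
\item There is an abelian scheme $C$ over $R_0$ with an isogeny $(b_1,\dots,b_r):C\to\cB^r$, and a torus torsor $\Xi=\spec_C\bigoplus_T\cL_T$. Here $T$ runs over a lattice of symmetric $r\times r$ matrices. The line bundle $\cL_T$ is relatively nef when $T$ is positive semidefinite, which we write as $T\geq0$. The group $\Gamma$ acts on these data over $R_0$, and it acts linearly on $(b_i)$.
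\item The decomposition $\Sigma$ of $\Omega$ defines a torus embedding $\Xi_\Sigma$. Let $\fY$ be its completion along the part of the closed fibre given by the cones which meet $\Omega^\circ$. Then $\Gamma$ acts freely on $\fY$, the map $\fY\to\fY/\Gamma$ is a Zariski locally trivial covering, and $\fY/\Gamma$ is the completion $\hat\cX$ of $\cX$ along its closed fibre. The divisor $D$ pulls back to the toric boundary.
\item Let $\mathcal V$ be a complete discrete valuation ring, with a map $\spec\mathcal V\to\cX$ which sends the generic point to $S_x$ and the closed point to the closed fibre. A lift to $\fY$ gives a point $v\in C(\mathcal V)$. The Raynaud extension of the corresponding semi-abelian scheme is the extension of $\cB_{\mathcal V}$ by $\mathbb G_m^r$ classified by the points $b_i(v)\in\cB(\mathcal V)=\cB^\vee(\mathcal V)$.
\end{enumerate}

For $r=0$ we simply have $C=S_x=\spec R$. In general, let $q:\fY\to C$ be the projection, which is flat. A $\Gamma$-stable ideal of $\cO_C$ generates an ideal on $\fY$. This descends to $\hat\cX$ and algebraizes to an ideal on $\cX$. If $Z\subset C$ is the zero set of the first ideal, we write $Z^\natural\subset S_x$ for the zero set of the last one. If the first ideal is locally generated by $c$ elements, then so is the last, by Nakayama's lemma and properness. For a $\Gamma$-stable locally closed set $V=Z\setminus Z'$ we put $V^\natural=Z^\natural\setminus Z'^\natural$.

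\begin{lemma}\label{points}
For every geometric point $y$ of $S_x$ there is a geometric point $v$ of $C$ such that:
\begin{enumerate}
\item for every $\Gamma$-stable locally closed $V\subset C$, we have $y\in V^\natural$ if and only if $v\in V$;
\item the Hermitian lattice $\Hom(E,A_y)$ is isometric to
$$
\{\varphi\in\Hom(E,\cB_v)\mid \varphi^\dagger b_i(v)=0\text{ for }1\leq i\leq r\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $r\geq1$. The closure of $y$ in $\cX$ meets the closed fibre. So there is a ring $\mathcal V$ as in (c) whose generic point lies over $y$. Take for $v$ the geometric generic point of the resulting $\mathcal V$-point of $C$. An ideal of $\cO_C$ and the associated ideal on $\cX$ generate the same ideal of $\mathcal V$, which gives (1).

By the theory of degeneration \cite[Chaps. II and III]{FC90}, homomorphisms from $E$ to the generic fibre correspond to homomorphisms from $E_{\mathcal V}$ to the Raynaud extension, compatibly with duals and polarizations. A homomorphism $\varphi:E_{\mathcal V}\to\cB_{\mathcal V}$ lifts to this extension exactly when the pulled-back extension splits, that is, when all $\varphi^\dagger b_i(v)$ vanish. The lift is unique because $\Hom(E,\mathbb G_m)=0$. Applying this to the finite extensions of $\mathcal V$ gives (2).
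\end{proof}

The torus has dimension $r(r+1)/2$. The next proposition says that it contributes only $r(r-1)/2$ to the cohomological dimension.

\begin{prop}\label{cusp}
For every nonempty $\Gamma$-stable locally closed subset $V\subset C$,
$$
\ccd(V^\natural)\leq\ccd(V)+r(r-1)/2 .
$$
\end{prop}

\begin{proof}
We may assume $r\geq1$. Put $e=\ccd(V)$. Let $Z$ be the closure of $V$, and let $I\subset\cO_C$ be the radical ideal of $Z'=Z\setminus V$. The complexes $\cG_a=R\sHom_{\cO_C}(I^a,\cO_Z)$ form a direct system. They are perfect because $C$ is regular.

\emph{Step 1. For every perfect complex $\cG$ on $C$ there is a functorial isomorphism}
\begin{equation}\label{fourier}
H^b(\fY,q^*\cG)\cong\prod_{T\geq0}H^b(C,\cG\otimes\cL_T).
\end{equation}
For a finite rational fan in $\Omega$, complete the torus embedding as in (b) and take $H^b$ of the pullback of $\cG$. A subdivision induces a proper map $f$ with $Rf_*\cO=\cO$, and the loci along which we complete correspond under $f$. By the theorem on formal functions, the group therefore depends only on the support $\tau$ of the fan. We call it $H(\tau)$; it is contravariant in $\tau$. The supports of finite subfans of $\Sigma$ are cofinal among all supports, and so are the rational polyhedral cones of full dimension in $\Omega$.

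For such a cone $\tau$, put $H'(\tau)=\prod_{T\in\tau^\vee}H^b(C,\cG\otimes\cL_T)$. This is the group obtained by completing $\Xi_\tau$ along the closed fibre of its closed stratum. So there is a map $H(\tau)\to H'(\tau)$. There is also a rational polyhedral cone $\tau'\subset\Omega$ which contains $\tau$ and whose interior contains $\tau\cap\Omega^\circ$. To construct it, take each face of $\tau$ which meets $\Omega^\circ$, and adjoin a small polyhedral neighbourhood of a point of its relative interior. The map $\Xi_\tau\to\Xi_{\tau'}$ sends the strata of these faces into the closed stratum, which gives $H'(\tau')\to H(\tau)$. Hence $H$ and $H'$ are isomorphic as pro-objects.

The system $H'$ is a product over $T$ of systems which are constant for $T\geq0$ and eventually zero otherwise. Its limit is the right side of \eqref{fourier}, and its $\varprojlim^1$ vanishes. The Milnor sequence for an exhaustion of $\fY$ by quasi-compact open subsets now gives \eqref{fourier}.

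\emph{Step 2. Given $a$ and a line bundle $\cL$ on $C$, there is $a'\geq a$ such that}
$$
H^b(C,\cG_a\otimes\cL\otimes\cL_T)\longrightarrow H^b(C,\cG_{a'}\otimes\cL\otimes\cL_T)
$$
\emph{vanishes for all $b>e$ and all $T\geq0$.}
Resolve the dual of $\cG_a\otimes\cL$ by sums of anti-ample line bundles, truncate far to the left, and dualize. This shows that $\cG_a\otimes\cL$ is a direct summand, in the derived category, of a bounded complex $\mathcal P$ of finite sums of ample line bundles. Let $\mathcal P'\subset\mathcal P$ be the subcomplex of terms in degrees $>e$. By Deligne's formula,
$$
\varinjlim_{a'}\Hom(\mathcal P',\cG_{a'}\otimes\cL)=H^0\big(V,(\mathcal P'^\vee\otimes\cL)|_V\big),
$$
where the right side is hypercohomology. It vanishes because $\ccd(V)=e$. So for some $a'$ the composite $\mathcal P'\to\mathcal P\to\cG_a\otimes\cL\to\cG_{a'}\otimes\cL$ is zero. For $T\geq0$ the terms of $\mathcal P\otimes\cL_T$ are sums of ample line bundles on an abelian scheme, so they have no higher cohomology. Therefore $H^b(C,\mathcal P'\otimes\cL_T)\to H^b(C,\mathcal P\otimes\cL_T)$ is surjective for $b>e$, and the claim follows.

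\emph{Step 3. Descent along $\Gamma$.}
For a positive definite $Q$ in the lattice of indices $T$, consider the divisor $D_Q=\sum_\rho\langle Q,y_\rho\rangle D_\rho$ on $\fY$. Here $\rho$ runs over the rays of $\Sigma$, and $y_\rho$ is the primitive generator. Then $\cO(-D_Q)\cong q^*\cL_Q$ and $D_{aQ}\geq aD$. Locally on $\fY$, the divisor $D_Q$ is bounded by a multiple of $D$. The $D_Q$ form a directed set, which is permuted by $\Gamma$.

Descend $q^*\cO_Z$ to $\hat\cX$ and choose an injective resolution $\mathcal J$ by $\cO_{\hat\cX}$-modules. Its pullback to $\fY$, again written $\mathcal J$, is a $\Gamma$-equivariant injective resolution. The inequalities above give maps $\cC_1\to\cC_2\to\cC_3$ of complexes of $\Gamma$-modules, where
\begin{align*}
\cC_1&=\varinjlim_a\Hom_{\cO_\fY}(I^a\cO(-aD),\mathcal J),\\
\cC_2&=\varinjlim_{a,Q}\Hom_{\cO_\fY}(I^a\cO(-D_Q),\mathcal J),\\
\cC_3&=\big(\varinjlim_a\sHom_{\cO_\fY}(I^a\cO(-aD),\mathcal J)\big)(\fY).
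\end{align*}
By \cite{BS73}, $\Gamma$ has a finite classifying space and cohomological dimension $r(r-1)/2$. In particular its cohomology commutes with filtered colimits.

The sheaves $\sHom(I^a\cO(-aD),\mathcal J)$ come from flasque sheaves on the noetherian space $\hat\cX$, and so does their colimit. The Cartan--Leray spectral sequence therefore identifies both $H^i(\Gamma,\cC_1)$ and $H^i(\Gamma,\cC_3)$ with the colimit over $a$ of the corresponding groups $\ext^i_{\cO_{\hat\cX}}$. By formal GAGA \cite[4.5.1]{EGA3} and Deligne's formula on $\cX$, this colimit is $H^i(V^\natural,\cO)$. Here $V^\natural$ carries the scheme structure given by the algebraized ideal of $Z$. Thus $H^i(V^\natural,\cO)$ is a direct summand of $H^i(\Gamma,\cC_2)$.

By Step 1,
$$
H^b(\cC_2)=\varinjlim_{a,Q}\ \prod_{T\geq0}H^b(C,\cG_a\otimes\cL_{-Q}\otimes\cL_T),
$$
and this vanishes for $b>e$ by Step 2. Hence $H^i(V^\natural,\cO)=0$ for $i>e+r(r-1)/2$. Since $V^\natural$ is quasi-affine, Lemma \ref{standard}(3) finishes the proof.
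\end{proof}

\section{Main results}

We now put $X=A_g$, and let $f_j:Y_{m,j}\to X$ be the schemes of flags of factors from Section 4. Forgetting members of a flag, with alternating signs, defines a complex
$$
J_m=\big[\,\Fp\to f_{1*}\Fp\to f_{2*}\Fp\to\dots\to f_{g-1*}\Fp\,\big]
$$
which starts in degree $0$. The flags of superspecial factors form closed subsets of the $Y_{m,j}$, and these define a complex $K_m$ in the same way. Restriction, followed by projection to degree $0$, gives maps
$$
J_m\longrightarrow K_m\longrightarrow\Fp
$$
of inverse systems. At a geometric point $A$ we have $\cH^b(K_m)_A=\widetilde H^{b-1}(\Pi_m(A),\Fp)$. Note that $g^2/2=d-g/2$.

\begin{thm}\label{stratum}
Let $S\subset X$ be an Ekedahl--Oort stratum, not the superspecial one if $g\in\{1,3\}$. For every quasi-coherent $\cF$ on $X$ we have $\varinjlim_m\ext^i_X((K_m)_S,\cF)=0$ for $i>d-g/2$.
\end{thm}

\begin{proof}
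Let $s=\dim S$. The immersion $S\to X$ is defined by $d-s$ equations. By adjunction and Lemma \ref{support}(1), it suffices to show that $\varinjlim\ext^i_S(K_m,\cG)=0$ for $i>s-g/2$ and all quasi-coherent $\cG$ on $S$. This holds for $i>s$ by \eqref{dimbound}. Since $S$ is quasi-affine, $\cG$ is a quotient of a free module. By descending induction on $i$ we may therefore assume $\cG=\cO_S$. By Theorem \ref{affine} and Lemma \ref{unramified}(1), it is then enough to prove that
\begin{equation}\label{local}
\varinjlim_m\ext^i_{S_x}(K_m,\cO)=0\qquad\text{for }i>s-r-n/2
\end{equation}
at every closed point $x\in S^{\min}$, because $r+n/2\geq g/2$. We keep the notation of Section 5.

\emph{Case 1: $S_0$ is large.}
Filter $K_m$ by the dimension $u$ of the largest member of a flag, with $u=0$ for the empty flag. By Corollary \ref{Smu}, the graded piece $K_{m,u}$ is the direct image of a complex of locally constant sheaves on $S_{m,u}$. For $u=0$ this complex is $\Fp$. For $u>0$ its $b$-th cohomology at $(A,B)$ is $\widetilde H^{b-2}(\Pi_m(B))$. The posets $\Pi_m(B)$ exhaust $P^\circ(\Hom(E,B)_{(p)})$, and $S_{m,u}$ has finitely many components. So by Proposition \ref{conn_proper}, the system $\cH^b(K_{m,u})$ is pro-zero for
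$$
b<\beta:=u/2.
$$

Suppose that $S_{m,u}$ is nonempty. Then $E[p]^u$ is a summand of the type of $S_0$. Removing it gives a large stratum of $A_{n-u}$, of dimension $\delta'>(n-u)/2$ by Lemma \ref{EO}. By Corollary \ref{Smu} and \eqref{dimS}, the map $S_{m,u}\to S$ is defined by $\delta-\delta'+ru$ equations.

Only finitely many isometry classes of lattices $\Hom(E,B)$ occur on $S_{m,u}$. Choose $\mu$ such that each contains $u$ independent vectors of norm at most $\mu$. Let $Z\subset C$ be the set of points $v$ for which there are independent $\varphi_1,\dots,\varphi_u\in\Hom(E,\cB_v)$ of norm at most $\mu$ with all $\varphi_j^\dagger b_i(v)=0$. Homomorphisms of bounded norm form a finite scheme over $R_0$. So $Z$ is closed and $\Gamma$-stable, and its fibres over $R_0$ have dimension at most $r(n-u)$. By Lemma \ref{points}, the finite map $S_{m,u}\times_SS_x\to S_x$ has image in $Z^\natural$. Lemma \ref{standard}(1) and Proposition \ref{cusp} give
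$$
\ccd(S_{m,u}\times_SS_x)\leq r(n-u)+r(r-1)/2 .
$$
By Lemma \ref{support}(2), we can apply Lemma \ref{prozero} to $(K_{m,u})_m$ on $S_x$ with
$$
\alpha=\delta-\delta'+rn+r(r-1)/2=s-r-\delta'.
$$
Since $\alpha-\beta\leq s-r-n/2$, we obtain \eqref{local}.

\emph{Case 2: $S_0$ is small.}
Let $\Lambda=\Hom(E_{R_0},\cB)$. It embeds isometrically in $\Hom(E,\cB_v)$ for every geometric point $v$ of $C$. By Corollary \ref{Smu}, every superspecial factor $B$ of $\cB_v$ extends to a constant abelian subscheme of $\cB$ over the strictly henselian ring $R_0$. Thus $\Hom(E,B)\subset\Lambda$. In particular, Lemma \ref{EO}(2) gives
\begin{equation}\label{nuLambda}
\nu(\Lambda)\geq n-2\delta.
\end{equation}
Put $\Lambda_v=\{\varphi\in\Lambda\mid\varphi^\dagger b_i(v)=0\text{ for all }i\}$. As $E$ has no points of order $p$, the quotient $\Lambda/\Lambda_v$ has no $p$-torsion. If $v$ is attached to $y$ as in Lemma \ref{points}, then
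\begin{equation}\label{stalk}
P_m(\Hom(E,A_y))\cong P_m(\Lambda_v),
\end{equation}
compatibly for all $m$. Indeed, a sublattice of $\Hom(E,\cB_v)$ which is unimodular at $p$ lies in $\Hom(E,B)$ for a superspecial factor $B$, hence in $\Lambda$.

Suppose first that $r=0$, so that $n=g$ and $s=\delta$. By \eqref{stalk} and Lemma \ref{unramified}(2), the terms of $K_m$ are constant on the affine scheme $S_x$. If $S$ is not superspecial, the posets $\Pi_m(A_y)$ exhaust $P(\Lambda_{(p)})$. If $S$ is superspecial, they exhaust $P^\circ(\Lambda_{(p)})$, and $\delta=0$. By \eqref{nuLambda} and Propositions \ref{conn} and \ref{conn_proper}, Lemma \ref{prozero} applies with $\alpha=0$ and $\beta=g/2-\delta$. This gives \eqref{local}, and it is the only place where the restriction on $g$ is used.

Now let $r\geq1$. Then $A_y$ is not superspecial, so the posets in \eqref{stalk} are the $\Pi_m(A_y)$. Let $h$ be the rank of $\Lambda$. For a finite set $\Psi\subset\Lambda$ put $Z(\Psi)=\{v\in C\mid\Psi\subset\Lambda_v\}$. This is the zero set of a $\Gamma$-stable ideal which is locally generated by $r|\Psi|$ elements. If $\varphi$ lies in the rational span of $\Psi$, then each $\varphi^\dagger b_i$ maps $Z(\Psi)$ into a finite subgroup scheme of $E$. In that case $Z(\Psi\cup\{\varphi\})$ is open and closed in $Z(\Psi)$.

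Let $\Psi,\Theta\subset\Lambda$ be finite sets such that $\Psi$ has rank $t$ and $\Psi\cup\Theta$ has rank $h$. Put $V(\Psi,\Theta)=Z(\Psi)\setminus\bigcup_{\varphi\in\Theta}Z(\{\varphi\})$. We claim that
\begin{equation}\label{arrangement}
\ccd V(\Psi,\Theta)\leq r(n-t)-(h-t).
\end{equation}
We use induction on $|\Theta|$. If $|\Theta|=h-t$, the maps $\varphi^\dagger b_i$ with $\varphi\in\Theta$ define a proper morphism
$$
V(\Psi,\Theta)\longrightarrow\spec R_0\times(E^r\setminus\{0\})^{h-t}.
$$
Its fibres have dimension at most $r(n-h)$, and the target has $\ccd\leq(r-1)(h-t)$. This gives \eqref{arrangement}. If $|\Theta|>h-t$, write $\Theta=\Theta'\sqcup\{\varphi\}$ with $\Psi\cup\Theta'$ of rank $h$. Then
$$
V(\Psi,\Theta)=V(\Psi,\Theta')\setminus V(\Psi\cup\{\varphi\},\Theta').
$$
If $\varphi$ lies in the span of $\Psi$, we have removed an open and closed subset. Otherwise we have removed a closed subset defined by $r$ equations, with $\ccd\leq r(n-t-1)-(h-t-1)$ by induction. Lemma \ref{support}(3) then proves the claim.

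Choose finite sets $\Phi_1\subset\Phi_2\subset\cdots$ of rank $h$ in $\Lambda$, such that $\Phi_m$ contains generators of every sublattice of discriminant at most $m$. Then $P_m(\Lambda_v)$ depends only on $\Lambda_v\cap\Phi_m$. Let $C_m^t\subset C$ be the closed set where $\Lambda_v\cap\Phi_m$ has rank at least $t$, and put $W_m^t=(C_m^t\setminus C_m^{t+1})^\natural$. The sets $C_m^t$ increase with $m$. So the inverse system $(K_m)$ on $S_x$ has a finite filtration with graded pieces
$$
K_m^{(t)}=(K_m)_{W_m^t},\qquad 0\leq t\leq h.
$$
We check the two hypotheses of Lemma \ref{prozero} for each $t$.

The set $C_m^t\setminus C_m^{t+1}$ is the disjoint union of the sets $V_\Psi=V(\Psi,\Phi_m\setminus\Psi)$, where $\Psi\subset\Phi_m$ has rank $t$. Each $V_\Psi$ is closed in this union, hence also open. It is open in $Z(\Psi_0)$ for a maximal independent subset $\Psi_0\subset\Psi$, so $V_\Psi^\natural\to S_x$ is defined by $rt$ equations. By \eqref{stalk} and Lemma \ref{unramified}(2), the terms of $K_m$ are locally constant on $V_\Psi^\natural$. Lemma \ref{support}(2), Proposition \ref{cusp} and \eqref{arrangement} give the first hypothesis with
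$$
\alpha=rt+r(n-t)-(h-t)+r(r-1)/2=s-r-\delta-(h-t).
$$

For the second hypothesis put $\beta=n/2-\delta-(h-t)$, and fix $m$. For $m'\geq m$, the map $K_{m'}^{(t)}\to K_m^{(t)}$ can be nonzero only at points $y\in W_m^t\cap W_{m'}^t$. Let $v$ be attached to such a point. Put $\Psi=\Lambda_v\cap\Phi_m$, and let $\Lambda'$ be the intersection of $\Lambda_v$ with the rational span of $\Psi$. The set $\Lambda_v\cap\Phi_{m'}$ has rank $t$ and contains $\Psi$, so it lies in $\Lambda'$. Hence the map on $\cH^b$ at $y$ is dual to
\begin{equation}\label{transition}
\widetilde H_{b-1}(P_m(\Lambda'))\longrightarrow\widetilde H_{b-1}(P_{m'}(\Lambda')).
\end{equation}
The lattice $\Lambda'$ lies between the lattice generated by $\Psi\subset\Phi_m$ and its saturation in $\Lambda$. So it belongs to a finite set which does not depend on $y$ or $m'$. Moreover $\Lambda'_{(p)}$ is a direct summand of $\Lambda_{(p)}$ of corank $h-t$. By \eqref{corank}, \eqref{nuLambda} and Proposition \ref{conn}, we get $\kappa(P(\Lambda'_{(p)}))\geq\beta$. Thus for $m'$ large, \eqref{transition} vanishes for all $b<\beta$ and all these $\Lambda'$. This shows that $\cH^b(K_m^{(t)})$ is pro-zero for $b<\beta$. Since $\alpha-\beta=s-r-n/2$, we obtain \eqref{local}.
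\end{proof}

For genus three we need the following classical fact.

\begin{lemma}\label{genus2}
We have $\ccd(A_2)\leq1$.
\end{lemma}

\begin{proof}
The products of elliptic curves form a divisor in $A_2$, which has a finite cover by an affine variety. Its complement has a finite cover by the moduli space of smooth curves of genus two with level structure. This space is affine in every characteristic by \cite{Igu60}. Now apply Lemma \ref{support}(3).
\end{proof}

\begin{thm}\label{ccd_bound}
For every prime $p$ and every $g\geq1$ we have $\ccd(A_g)\leq g^2/2$.
\end{thm}

\begin{proof}
We use induction on $g$. The curve $A_1$ is affine, so let $g\geq2$. Let $\cF$ be coherent, let $i>g^2/2$, and take $\xi\in H^i(X,\cF)=\ext^i_X(\Fp,\cF)$.

Assume first that $g\neq3$. Filter $K_m$ by the Ekedahl--Oort strata. Theorem \ref{stratum} shows that $\xi$ maps to zero in $\ext^i_X(K_m,\cF)$ for some $m$, hence also in $\ext^i_X(J_m,\cF)$. Consider a component $Y$ of $Y_{m,j}$ with $j\geq1$, and let $g_0,\dots,g_j$ be as in \eqref{product}. By induction and Lemma \ref{standard},
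$$
\ccd(Y)\leq\sum_l g_l^2/2=\dim Y-g/2.
$$
The map $Y\to X$ is defined by $d-\dim Y$ equations. So $\ext^a_X(f_{j*}\Fp,\cF)=0$ for $a>d-g/2$. The cone of $J_m\to\Fp$ is quasi-isomorphic to a complex with the terms $f_{j*}\Fp$ in degrees $j-1\geq0$. Its $\ext^i$ into $\cF$ therefore vanishes, and $\ext^i_X(\Fp,\cF)\to\ext^i_X(J_m,\cF)$ is injective. Hence $\xi=0$.

Now let $g=3$, so that $d=6$ and $i\geq5$. Let $X'$ be the complement of the superspecial points. By Theorem \ref{stratum}, $\xi$ maps to zero in $\ext^i_X((K_m)_{X'},\cF)$ for large $m$. Put $Y=Y_{m,1}$, and enlarge $m$ so that $Z=f_1(Y)$ contains the finitely many superspecial points. Then $(\Fp)_{X\setminus Z}=(K_m)_{X\setminus Z}$ is a subcomplex of $(K_m)_{X'}$. So $\xi$ vanishes on $X\setminus Z$, and it comes from $\ext^i_X((\Fp)_Z,\cF)$.

Let $f':Y\times_XY\to X$ be the natural map. There is an exact sequence
$$
0\longrightarrow(\Fp)_Z\longrightarrow f_{1*}\Fp\longrightarrow\cE\longrightarrow0\qquad\text{with }\cE\subset f'_*\Fp .
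$$
By \eqref{product} and Lemma \ref{genus2}, both $Y$ and $Y\times_XY$ have $\ccd\leq1$. The maps $f_1$ and $f'$ are defined by $2$ and $4$ equations. Hence $\ext^a_X(f_{1*}\Fp,\cF)=0$ for $a\geq4$, and $\ext^a_X(f'_*\Fp,\cF)=0$ for $a\geq6$. By \eqref{dimbound} for $f'_*\Fp/\cE$, we also get $\ext^a_X(\cE,\cF)=0$ for $a\geq6$. It follows that $\ext^i_X((\Fp)_Z,\cF)=0$, so $\xi=0$.
\end{proof}

\begin{thm}\label{ordinary}
The ordinary locus $S\subset A_g$ has $\ccd(S)=g(g-1)/2$. Consequently $\ccd(A_g)\geq g(g-1)/2$.
\end{thm}

\begin{proof}
Put $e=g(g-1)/2$. For a closed point $x\in S^{\min}$, Proposition \ref{cusp} with $V=C$ gives
$$
\ccd(S_x)\leq rn+r(r-1)/2=e-n(n-1)/2\leq e.
$$
As $S^{\min}$ is affine, flat base change yields $\ccd(S)\leq e$.

For the reverse inequality, Lemma \ref{standard}(1) lets us take $N$ to be an odd prime $\ell\neq p$. Choose $x$ with $r=g$, so that $C=\spec k$, and take $V=C$ in the proof of Proposition \ref{cusp}. The complex $\cC_2$ then has cohomology only in degree $0$. This cohomology is the module of Fourier series supported in $\{T\mid T+Q\geq0\}$ for some $Q$. The constant term is a $\Gamma$-equivariant retraction of the inclusion of constants $k\to\cC_1\to\cC_2$. Hence $H^e(\Gamma,k)$ injects into $H^e(\Gamma,\cC_1)=H^e(S_x,\cO)$.

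By Borel--Serre duality \cite{BS73}, $H^e(\Gamma,k)$ is the space of $\Gamma$-coinvariants of the Steinberg module of $\GL_g(\QQ)$ over $k$. It is nonzero, since it surjects onto the Steinberg module of $\GL_g(\mathbb F_\ell)$; see \cite{LS76}. Finally, the morphisms $S_x\to S\to A_g$ are affine, so $e\leq\ccd(S)\leq\ccd(A_g)$.
\end{proof}

By Lemma \ref{standard}(2), these two theorems hold over any field of characteristic $p$. This proves Theorem \ref{main_thm}.

\begin{cor}\label{lef}
Let $A_g^\Sigma$ be a smooth projective toroidal compactification, and let $\hat A_g^\Sigma$ be its completion along the boundary. For every vector bundle $\cE$ on $A_g^\Sigma$, the map
$$
H^i(A_g^\Sigma,\cE)\longrightarrow H^i(\hat A_g^\Sigma,\hat\cE)
$$
is bijective for $i<\lceil g/2\rceil-1$ and injective for $i=\lceil g/2\rceil-1$.
\end{cor}

\begin{proof}
Put $\cF=\cE^\vee\otimes\Omega^d_{A_g^\Sigma}$. By formal duality \cite[Chap. III, Thm. 3.3]{Har70}, the map is dual to $H^{d-i}_D(A_g^\Sigma,\cF)\to H^{d-i}(A_g^\Sigma,\cF)$. The cokernel of this map embeds in $H^{d-i}(A_g,\cF)$, and its kernel is a quotient of $H^{d-i-1}(A_g,\cF)$. Now apply Theorem \ref{ccd_bound}.
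\end{proof}

\begin{cor}\label{integral}
Let $\cF$ be a coherent sheaf on $A_{g,N}$ over $\ZZ[1/N]$. The map
$$
H^i(A_{g,N},\cF)\longrightarrow H^i(A_{g,N}\otimes\QQ,\cF_\QQ)
$$
is surjective for $i>g^2/2$ and bijective for $i>g^2/2+1$. In particular $\ccd(A_{g,N})\leq d-2$ for $g\geq5$.
\end{cor}

\begin{proof}
The kernel and cokernel of $\cF\to\cF\otimes\QQ$ are filtered unions of successive extensions of coherent sheaves on fibres of positive characteristic. By Theorem \ref{main_thm} they have no cohomology above degree $g^2/2$. This gives the first assertion. For $g\geq5$ we have $\lfloor g^2/2\rfloor+1\leq d-2$, and the generic fibre has $\ccd\leq d-2$ by \cite[Thm. 1.1]{Fan25}.
\end{proof}

\begin{rmk}\label{limit}
The range in Theorem \ref{stratum} cannot be enlarged. Take the stratum $S$ with $z=\lfloor g/2\rfloor$ and $\psi(g)=1$, which has dimension $\lceil g/2\rceil$. The proof of Lemma \ref{EO}(3) shows that its type has no summand $E[p]$. So $K_m=\Fp$ on $S$ for all $m$, while $H^{d-\lceil g/2\rceil}_S(X,\cO_X)\neq0$ because $S$ is smooth and quasi-affine. A proof of the bound $d-g$ along these lines would have to find cancellation between different strata.
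\end{rmk}

\begin{thebibliography}{EvdG09}

\bibitem[BS04]{BS04}
C.~D. Bennett and S.~Shpectorov.
\newblock A new proof of a theorem of Phan.
\newblock {\em J. Group Theory}, 7:287--310, 2004.

\bibitem[BS73]{BS73}
A.~Borel and J.-P. Serre.
\newblock Corners and arithmetic groups.
\newblock {\em Comment. Math. Helv.}, 48:436--491, 1973.

\bibitem[Box15]{Box15}
G.~Boxer.
\newblock {\em Torsion in the coherent cohomology of Shimura varieties and Galois representations}.
\newblock PhD thesis, Harvard University, 2015. arXiv:1507.05922.

\bibitem[BR15]{BR15}
J.~H. Bruinier and M.~Westerholt-Raum.
\newblock Kudla's modularity conjecture and formal Fourier--Jacobi series.
\newblock {\em Forum Math. Pi}, 3:e7, 2015.

\bibitem[BR24]{BR24}
J.~H. Bruinier and M.~Raum.
\newblock Formal Siegel modular forms for arithmetic subgroups.
\newblock {\em Trans. Amer. Math. Soc. Ser. B}, 11:1394--1434, 2024.

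\bibitem[CO11]{CO11}
C.-L. Chai and F.~Oort.
\newblock Monodromy and irreducibility of leaves.
\newblock {\em Ann. of Math.}, 173:1359--1396, 2011.

\bibitem[DGM09]{DGM09}
A.~Devillers, R.~Gramlich, and B.~M\"uhlherr.
\newblock The sphericity of the complex of nondegenerate subspaces.
\newblock {\em J. London Math. Soc.}, 79:684--700, 2009.

\bibitem[EvdG09]{EvdG09}
T.~Ekedahl and G.~van~der Geer.
\newblock Cycle classes of the E-O stratification on the moduli of abelian varieties.
\newblock In {\em Algebra, arithmetic, and geometry, Vol. I}, Progr. Math. 269. Birkh\"auser, 2009.

\bibitem[FC90]{FC90}
G.~Faltings and C.-L. Chai.
\newblock {\em Degeneration of abelian varieties}.
\newblock Springer, 1990.

\bibitem[Fan25]{Fan25}
H.~Fan.
\newblock On the cohomological dimension of Siegel modular varieties and the modularity of formal Siegel modular forms.
\newblock arXiv:2511.00799, 2025.

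\bibitem[Flo24]{Flo24}
M.~Flores.
\newblock Modularity of formal Fourier--Jacobi series from a cohomological point of view.
\newblock arXiv:2411.12691, 2024.

\bibitem[GK19]{GK19}
W.~Goldring and J.-S. Koskivirta.
\newblock Strata Hasse invariants, Hecke algebras and Galois representations.
\newblock {\em Invent. Math.}, 217:887--984, 2019.

\bibitem[Gro61]{EGA3}
A.~Grothendieck.
\newblock \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie.
\newblock {\em Publ. Math. IH\'ES}, 11, 1961.

\bibitem[Har10]{Har10}
S.~Harashita.
\newblock Ekedahl--Oort strata contained in the supersingular locus and Deligne--Lusztig varieties.
\newblock {\em J. Algebraic Geom.}, 19:419--438, 2010.

\bibitem[Har68]{Har68}
R.~Hartshorne.
\newblock Cohomological dimension of algebraic varieties.
\newblock {\em Ann. of Math.}, 88:403--450, 1968.

\bibitem[Har70]{Har70}
R.~Hartshorne.
\newblock {\em Ample subvarieties of algebraic varieties}.
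\newblock Lecture Notes in Math. 156. Springer, 1970.

\bibitem[Igu60]{Igu60}
J.~Igusa.
\newblock Arithmetic variety of moduli for genus two.
\newblock {\em Ann. of Math.}, 72:612--649, 1960.

\bibitem[Kud97]{Kud97}
S.~S. Kudla.
\newblock Algebraic cycles on Shimura varieties of orthogonal type.
\newblock {\em Duke Math. J.}, 86:39--78, 1997.

\bibitem[Lan16]{Lan16}
K.-W. Lan.
\newblock Higher Koecher's principle.
\newblock {\em Math. Res. Lett.}, 23:163--199, 2016.

\bibitem[LS18]{LS18}
K.-W. Lan and B.~Stroh.
\newblock Compactifications of subschemes of integral models of Shimura varieties.
\newblock {\em Forum Math. Sigma}, 6:e18, 2018.

\bibitem[LS76]{LS76}
R.~Lee and R.~H. Szczarba.
\newblock On the homology and cohomology of congruence subgroups.
\newblock {\em Invent. Math.}, 33:15--53, 1976.

\bibitem[Oor75]{Oor75}
F.~Oort.
\newblock Which abelian surfaces are products of elliptic curves?
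\newblock {\em Math. Ann.}, 214:35--47, 1975.

\bibitem[Oor01]{Oor01}
F.~Oort.
\newblock A stratification of a moduli space of abelian varieties.
\newblock In {\em Moduli of abelian varieties}, Progr. Math. 195, pages 345--416. Birkh\"auser, 2001.

\bibitem[PW22]{PW}
K.~I. Piterman and V.~Welker.
\newblock Homotopy properties of the complex of frames of a unitary space.
\newblock arXiv:2208.12626, 2022.

\bibitem[Qui78]{Qui78}
D.~Quillen.
\newblock Homotopy properties of the poset of nontrivial $p$-subgroups of a group.
\newblock {\em Adv. Math.}, 28:101--128, 1978.

\bibitem[vdKL11]{vdKL11}
W.~van~der Kallen and E.~Looijenga.
\newblock Spherical complexes attached to symplectic lattices.
\newblock {\em Geom. Dedicata}, 152:197--211, 2011.

\end{thebibliography}

\end{document}
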